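\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Sph{\mathbb{S}}
\def\E{\mathbb{E}}
\def\e{\mathbf{e}}
\def\d{\mathrm{d}}
\def\X{\mathbf{X}}
\def\g{\mathfrak{g}}
\def\st{\mathsf{t}}
\def\sfp{\mathsf{p}}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Degenerate Densities in the Plane]{On the Differentiability of Optimal Transports from Degenerate Densities in the Plane, and the Weyl Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
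We prove that a strictly convex solution of $\det D^2u=f$ in the plane is locally $C^{2+\delta}$ if $f$ is doubling and $\sqrt f$ is Lipschitz.
Nothing is assumed about the shape of the zero set of $f$, and every nonnegative real analytic function is admissible.
It follows that the optimal transport from such a density to a positive one is $C^{1+\delta}$ in the interior.
It also follows that every real analytic metric of nonnegative curvature on the sphere has a $C^{2+\delta}$ isometric embedding in $\R^3$.
\end{abstract}
\maketitle

\section{Introduction}

Given two densities $f$ and $g$ of equal mass, the optimal transport problem for quadratic cost consists of finding, among the maps that carry $f$ to $g$, one whose mean squared displacement is least.
By a theorem of Brenier (\cite{B}), the minimizer is the gradient of a convex function, $T=\nabla u$, and $u$ is a weak solution of the Monge--Amp\`ere equation
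\[
g(\nabla u)\det D^2u=f.
\]
Equations of the same form govern two classical problems of convex geometry, those of Minkowski and Weyl.

When $f$ and $g$ are positive and H\"older continuous and the target is convex, Caffarelli proved that $T$ has H\"older continuous derivatives in the interior (\cite{C1,C3}).
He extended this to the boundary of smooth, uniformly convex domains (\cite{C4}).
The assumptions on the domains have since been reduced by Chen, Liu, and Wang (\cite{CLW}) and by Collins and Tong (\cite{CT}); see also \cite{CFT}.

Jhaveri and Savin took up the case of densities that vanish (\cite{JS}).
They showed that $T$ is H\"older continuous whenever $f$ and $g$ are doubling measures on convex domains.
In the plane, they also determined the higher regularity of $T$ when the densities behave like powers of the distance to the boundary.
The first of these results applies to densities with very complicated zero sets, polynomials for instance.
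The second depends on knowing exactly where and how the densities vanish.
This leaves a basic question:
\[
\text{\it Is $T$ differentiable across an arbitrary zero set of $f$?}
\]

Equivalently, one asks whether solutions of the degenerate Monge--Amp\`ere equation are classical.
The general theory of this equation stops at $C^{1,1}$; see Guan (\cite{G1}), Guan, Trudinger, and Wang (\cite{GTW}), and the examples of Wang (\cite{W}).
In the plane, more is known in two situations.
Guan (\cite{G2}) and Guan and Sawyer (\cite{GS}) proved that $C^{1,1}$ solutions are smooth for certain right-hand sides of finite type, provided one eigenvalue of $D^2u$ is known to be bounded below.
Daskalopoulos and Savin (\cite{DS}) proved $C^{2+\delta}$ regularity when the right-hand side is $|x|^\alpha$, $\alpha>0$, times a positive H\"older function, by analyzing the blow-ups at the origin.
To our knowledge, the continuity of $D^2u$ was not known for a general nonnegative polynomial.

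In this paper, we answer the question in the plane.
The doubling conditions below are defined in Section~\ref{sec: prelim}.

\begin{theorem}
\label{thm: OT}
Let $X$ and $Y$ be open, bounded convex sets in $\R^2$, and let $f$ and $g$ be densities of equal mass on $X$ and $Y$ that are doubling up to the boundary.
Suppose that $\sqrt f$ is locally Lipschitz in $X$ and that $g$ is positive and locally $C^\theta$ in $Y$, for some $\theta\in(0,1]$.
Then the optimal transport taking $f$ to $g$ belongs to $C^{1+\delta}_{\rm loc}(X)$, where $\delta>0$ depends only on $\theta$ and the doubling constant of $f$.
\end{theorem}

The square root of a nonnegative $C^{1,1}$ function is locally Lipschitz, and nonnegative analytic functions are doubling (Lemma~\ref{lem: analytic} and Remark~\ref{rmk: analytic}).
So $f$ can be any nonzero, nonnegative function that is real analytic near $\overline X$.
Its zero set may contain isolated points, crossing curves, and cusps.

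Theorem~\ref{thm: OT} is a consequence of our second result, a Schauder theorem for the degenerate equation.

\begin{theorem}
\label{thm: MA}
Let $\Omega\subset\R^2$ be open and convex, and let $u$ be a strictly convex Alexandrov solution of
\[
\det D^2u=aG^2 \text{ in } \Omega,
\]
where $a$ is positive and locally $C^\theta$, for some $\theta\in(0,1]$, and $G$ is locally Lipschitz.
Suppose that the Monge--Amp\`ere measure of $u$ is doubling on sections.
Then $u\in C^{2+\delta}_{\rm loc}(\Omega)$, where $\delta>0$ depends only on $\theta$ and the doubling constant.
\end{theorem}

\begin{remark}
\label{rmk: sharp}
The theorem is sharp in three respects (see Section~\ref{sec: examples}).
If $G$ is only $C^{\vartheta}$, for any given $\vartheta<1$, then $u$ need not be $C^{1,1}$.
The exponent $\delta$ cannot be chosen independently of the doubling constant.
And without strict convexity, $u$ need not be $C^2$, even when the right-hand side is $x_2^2$.
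On the other hand, we do not find the best $\delta$, our estimates are interior ones, and our proof is restricted to two dimensions.
\end{remark}

Our final results are geometric.
The Weyl problem is to realize a metric $\g$ on $\Sph^2$ with Gauss curvature $K\geq0$ as a convex surface in $\R^3$.
For $K>0$, it was solved by Lewy in the analytic case (\cite{L}) and by Nirenberg and Pogorelov in the smooth case (\cite{N,P}).
For $K\geq0$, Guan and Li (\cite{GL}) and Hong and Zuily (\cite{HZ}) constructed a $C^{1,1}$ embedding.
It need not be $C^3$, even if $\g$ is analytic and $K$ vanishes at only one point (\cite{BS,I}).
The question of which metrics have a $C^{2+\delta}$ embedding goes back to \cite{GL}, and has been studied for special isolated zeros of $K$ in \cite{DS,J}.
We show that every analytic metric has one.

\begin{theorem}
\label{thm: weyl}
Let $\g$ be a real analytic metric on $\Sph^2$ with $K\geq0$.
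Then $(\Sph^2,\g)$ has a $C^{2+\delta}$ isometric embedding in $\R^3$ as a convex surface, for some $\delta>0$.
The same is true if $\g$ is $C^4$, $K\geq0$, and the functions $K\circ\exp_p$ are doubling in a disk about the origin, with radius and constant independent of $p\in\Sph^2$.
\end{theorem}

\begin{corollary}
\label{cor: minkowski}
If the surface area measure of a convex body in $\R^3$ has a real analytic density on $\Sph^2$, possibly with zeros, then the support function of the body is in $C^{2+\delta}(\Sph^2)$, for some $\delta>0$.
\end{corollary}

At the center of our proofs is the following observation.
Fix a direction $\e$ and a small section of $u$ with diameter $d$, and let $\lambda$ be the average size of $u_{\e\e}$ along the central chord in that direction.
After the section is normalized, the square root of the right-hand side varies by at most $Cd/\lambda$ in the direction of $\e$, apart from the small effect of $a$.
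So either $u_{\e\e}$ is already small, or the right-hand side is almost a function of one variable.
In the second case, a partial Legendre transform makes the equation almost linear, and $u$ is close to a parabola along the chord.
Since we work on one line at a time, we never have to classify blow-ups or describe the zero set.

Several of our tools are borrowed.
The geometry of sections is Caffarelli's (\cite{C2}).
The partial Legendre transform is used for degenerate equations in \cite{G2,GS,DS}, and a Lipschitz bound on $\sqrt f$ plays a role in the planar $C^{1,1}$ estimates of \cite{G1}.
Comparison with a flat model governed by a Grushin operator is the strategy of \cite{DS,JS}.
The use of a time-changed Brownian motion for such operators goes back to \cite{MO}.

The rest of the paper has five sections.
Section~\ref{sec: prelim} recalls facts about doubling measures.
Section~\ref{sec: flat} treats the linear equation associated with a density of one variable, and Section~\ref{sec: flat implies smooth} transfers the result to the Monge--Amp\`ere equation.
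We prove Theorems~\ref{thm: OT} and \ref{thm: MA} in Section~\ref{sec: proofs}, and Theorem~\ref{thm: weyl} and Corollary~\ref{cor: minkowski} in Section~\ref{sec: geometry}.

\section{Preliminaries}
\label{sec: prelim}

The letters $c$ and $C$ stand for positive constants whose values can differ between occurrences.
Their dependence is indicated in each section.
If $S$ is a bounded convex set, $rS$ is its dilation by $r$ about its center of mass.
The Monge--Amp\`ere measure of a convex function is $Mu(E):=|\partial u(E)|$, and $u$ is an Alexandrov solution of $\det D^2u=f$ if $Mu=f\,\d x$.
For $u\in C^1(\Omega)$, we write
\[
S_h(x_0):=\{x\in\Omega: u(x)<u(x_0)+\nabla u(x_0)\cdot(x-x_0)+h\}.
\]

\begin{definition}
Consider the inequality
\begin{equation}
\label{eqn: doubling}
\mu(S)\leq C_0\,\mu(\tfrac12S).
\end{equation}
A measure $\mu$ is {\it doubling in} $\Omega$ if \eqref{eqn: doubling} holds for all open convex $S\Subset\Omega$.
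It is {\it doubling up to the boundary} of $X$ if its support is $\overline X$ and \eqref{eqn: doubling} holds for all open, bounded convex $S$ with center of mass in $\overline X$.
The measure $Mu$ is {\it doubling on sections} if it satisfies \eqref{eqn: doubling} for all sets $S=\{u<\ell\}\Subset\Omega$ with $\ell$ affine.
\end{definition}

We use two known results.
The first is due to Caffarelli (\cite{C2}; see also \cite[Chapters 3 and 5]{Gu}).

\begin{lemma}
\label{lem: caff}
Let $u$ be convex in an open convex set $\Omega\subset\R^2$, and suppose that $Mu$ is doubling on sections.
\begin{enumerate}[\rm(i)]
\item If $u$ agrees with a supporting affine function on a set with more than one point, then this set has no extreme points in $\Omega$.
\item If $u$ is strictly convex, then $u\in C^1(\Omega)$, and there are constants $\sigma\in(0,1)$ and $C_1\geq1$, depending only on $C_0$, with the following property.
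Whenever $S_h(x_0)\Subset\Omega$, there is an invertible matrix $A$ such that
\[
\tilde u(x):=\frac{u(x_0+Ax)-u(x_0)-\nabla u(x_0)\cdot Ax}{h}
\]
satisfies $B_2\subset\{\tilde u<1\}\subset B_{C_1}$ and, for all $x,y\in B_1$,
\begin{equation}
\label{eqn: normalized}
\begin{gathered}
|\nabla\tilde u(x)-\nabla\tilde u(y)|\leq C_1|x-y|^\sigma,\\
\tilde u(y)-\tilde u(x)-\nabla\tilde u(x)\cdot(y-x)\geq C_1^{-1}|x-y|^{1/\sigma}.
\end{gathered}
\end{equation}
\end{enumerate}
\end{lemma}

The second is \cite[Theorem 1.1]{JS}, applied to the transport and to its inverse.

\begin{lemma}
\label{lem: JS}
The optimal transport between two densities that are doubling up to the boundaries of bounded convex sets $X$ and $Y$ is a homeomorphism from $\overline X$ to $\overline Y$.
\end{lemma}

Next, we show that analytic functions are doubling.
Estimates of this kind are well known (see \cite{Br,RY}).
We include a proof because we need uniformity in a parameter.

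\begin{lemma}
\label{lem: analytic}
Let $F(y,x)\geq0$ be real analytic near $(y_0,x_0)\in\R^k\times\R^2$.
Then $F(y,\cdot)$ is doubling in a disk about $x_0$, with radius and constant independent of $y$ near $y_0$.
\end{lemma}

\begin{proof}
Let $z=(y,x,A)$, with $A$ a $2\times2$ matrix, and let $z_0=(y_0,x_0,0)$.
For $z$ in a complex neighborhood of $z_0$, the functions
\[
F_z(\zeta):=F(y,x+A\zeta)=\sum_\gamma c_\gamma(z)\zeta^\gamma
\]
are holomorphic and uniformly bounded in the polydisk of radius $8$.
So $|c_\gamma|\leq C8^{-|\gamma|}$ there.
The ring of holomorphic germs at $z_0$ is Noetherian.
Hence the ideal generated by all the $c_\gamma$ is generated by those with $|\gamma|\leq N$, for some $N$.
By Cartan's division theorem with bounds (\cite[Section 6.3]{H}), on a fixed small polydisk about $z_0$, every bounded holomorphic function whose germ is in this ideal is a combination of the generators, with coefficients bounded by a constant times its supremum.
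Thus, for $z$ near $z_0$ and all $\gamma$,
\[
|c_\gamma(z)|\leq C8^{-|\gamma|}m(z) \text{ with } m(z):=\max_{|\beta|\leq N}|c_\beta(z)|.
\]

If $m(z)=0$, then $F_z\equiv0$.
Otherwise, the functions $F_z/m(z)$ are uniformly bounded in the polydisk of radius $4$, and each has a Taylor coefficient of order at most $N$ with modulus one.
So they form a normal family, no limit of which vanishes identically on the real disk $B_1$.
Consequently, $\int_{B_2}F_z\leq C\int_{B_1}F_z$ for real $z$ near $z_0$.
This is the doubling inequality for small ellipses near $x_0$.
By John's lemma, every bounded convex set $S$ satisfies $\mathcal E\subset S\subset4\mathcal E$ for an ellipse $\mathcal E$ with the same center of mass.
Three applications of the inequality for ellipses give \eqref{eqn: doubling}.
\end{proof}

\begin{remark}
\label{rmk: analytic}
If $X$ is bounded and convex and $F\geq0$ is analytic near $\overline X$ and not identically zero in $X$, then its restriction to $X$ is doubling up to the boundary.
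Indeed, let $S$ have its center of mass in $\overline X$, and let $\mathcal E$ be the John ellipse of $(\frac12S)\cap X$, so that $S\cap X\subset C\mathcal E$.
For a small $\epsilon>0$ independent of $S$, Lemma~\ref{lem: analytic} shows that overlapping translates of $\epsilon\mathcal E$ with centers in $\overline X$ have comparable mass.
A bounded number of them cover $S\cap X$, and each is joined to $\epsilon\mathcal E$ by a chain of bounded length.
\end{remark}

Last, we recall that H\"older regularity can be tested along lines.

\begin{lemma}
\label{lem: differences}
Let $\delta\in(0,1)$, and let $u$ be continuous near the closure of a bounded open set $U$.
If
\[
|u(x+3z)-3u(x+2z)+3u(x+z)-u(x)|\leq C|z|^{2+\delta}
\]
for all $x\in U$ and all $|z|\leq c$, then $u\in C^{2+\delta}_{\rm loc}(U)$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a standard mollifier, and set
\[
u_r(x):=\int\big(3u(x+rz)-3u(x+2rz)+u(x+3rz)\big)\varphi(z)\,\d z.
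\]
Then $u_r=u*J_r$, where $J_r=r^{-2}J(\cdot/r)$ for some $J\in C_c^\infty(\R^2)$, and $|u_r-u|\leq Cr^{2+\delta}$.
Since
\[
u_r-u_{2r}=(u-u_{2r})*J_r-(u-u_r)*J_{2r},
\]
we have $|D^j(u_r-u_{2r})|\leq Cr^{2+\delta-j}$ on compact subsets of $U$, for $j\leq3$.
Summing over dyadic $r$ proves the lemma.
\end{proof}

\section{The Flat Case}
\label{sec: flat}

If the right-hand side of the Monge--Amp\`ere equation is a function $\phi(t)$ of one variable, the partial Legendre transform of a solution is annihilated by
\[
L:=\partial_{tt}+\phi(t)\partial_{pp}.
\]
In this section, we show that approximate solutions are smooth in $p$ under very weak assumptions on $\phi$.

Fix $b\in(0,1)$ and $\Lambda\geq1$, and let $Q:=[-b,b]^2$.
We assume that $\phi\geq0$ is continuous on $[-b,b]$ and that
\begin{equation}
\label{eqn: phi}
\frac1\Lambda\leq\int_I\phi\leq\Lambda \text{ for every interval } I\subset[-b,b] \text{ of length } \frac b4.
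\end{equation}
Here constants depend only on $b$ and $\Lambda$.

Let $\st_r$ be a Brownian motion on the line with generator $\partial_{tt}$ and $\st_0=0$, and let $\tau$ be its exit time from $(-b,b)$.
Define
\[
V_r:=\int_0^r\phi(\st_{r'})\,\d r' \text{ and } V:=V_\tau.
\]

\begin{lemma}
\label{lem: moments}
We have $\E\tau+\E V+\E V^{-1}\leq C$.
\end{lemma}

\begin{proof}
The Green function of $(-b,b)$ with pole at $0$ is $(b-|t|)/2$.
So
\[
\E\tau+\E V=\frac12\int_{-b}^b(b-|t|)(1+\phi(t))\,\d t\leq C.
\]
Given $k>0$, let $y$ solve $y''=k\phi y$ with $y(\pm b)=1$.
Then $y$ is positive and convex, and $y(0)=\E e^{-kV}$ by the Feynman--Kac formula.
Up to a reflection, $y'(0)\geq0$, so that $y$ is nondecreasing on $[0,b]$.
For $t=0$ and $t=b/2$, \eqref{eqn: phi} gives $y'(t+b/4)\geq ky(t)/\Lambda$.
Hence,
\[
y(t+b/2)\geq\frac{bk}{4\Lambda}y(t).
\]
It follows that $\E e^{-kV}\leq\min\{1,Ck^{-2}\}$.
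Integrating in $k$ over $(0,\infty)$ yields $\E V^{-1}\leq C$.
\end{proof}

\begin{proposition}
\label{prop: linear}
Suppose that $\partial_p^jW\in C^2(Q)$ for all $j\geq0$, and that, in $Q$,
\[
|W|+|W_p|\leq\Lambda,\quad W_{pp}\geq0,\quad W_p(\tfrac b2,t)-W_p(-\tfrac b2,t)\geq\frac1\Lambda,
\]
and
\[
|\partial_p^jLW|\leq\eta(1+\phi) \text{ for } j=0,1,2,3.
\]
If $\eta\leq c$, then
\[
c\leq W_{pp}(0,0)\leq C \text{ and } |W_{ppp}(p,0)|\leq C \text{ for } |p|\leq\frac b4.
\]
\end{proposition}

\begin{proof}
{\bf Step 1:} We prove the upper bounds.

Let $\chi=\chi(p)$ be a smooth cutoff, supported in $(-b,b)$ and equal to one on $[-b/2,b/2]$.
Set $z:=\chi W$, extended by zero to all $p\in\R$.
Then
\[
Lz=\chi LW+\phi R \text{ with } R:=2\chi'W_p+\chi''W.
\]
The function $R$ is bounded by $C$ and is supported in $\{b/2\leq|p|\leq b\}$.

Let $H_v:=e^{v\partial_{pp}}$ be the heat semigroup on the line.
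For fixed $p$, apply It\^o's formula to $r\mapsto\partial_p^3H_{V_r}[z(\cdot,\st_r)](p)$, and stop at $\tau$.
This gives
\[
\begin{split}
z_{ppp}(p,0)=\E\,\partial_p^3H_V[z(\cdot,\st_\tau)](p)
&-\E\int_0^\tau H_{V_r}[\partial_p^3(\chi LW)(\cdot,\st_r)](p)\,\d r\\
&-\E\int_0^\tau\phi(\st_r)\,\partial_p^3H_{V_r}[R(\cdot,\st_r)](p)\,\d r.
\end{split}
\]
Let $|p|\leq b/4$.
Since $|\partial_p^3H_vz|\leq Cv^{-1}\sup|z_p|$, the first term is bounded by $C\,\E V^{-1}$.
The second is bounded by $C\eta(\E\tau+\E V)$.
At distance at least $b/4$ from its pole, the third derivative of the heat kernel is bounded uniformly in time.
So the last term is bounded by $C\,\E V$.
Lemma~\ref{lem: moments} now shows that $|W_{ppp}(p,0)|\leq C$.
As $|W_p|\leq\Lambda$, we also have $W_{pp}(0,0)\leq C$.

\medskip
{\bf Step 2:} We prove the lower bound.

Let $z:=W_{pp}$, so that $z\geq0$ and $|Lz|\leq\eta(1+\phi)$.
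Let $\beta$ be a Brownian motion with generator $\partial_{pp}$, starting at $0$ and independent of $\st$, and set $\sfp_r:=\beta_{V_r}$.
The process $(\sfp_r,\st_r)$ has generator $L$.
Stopping it when it reaches $\partial Q$, and using $z\geq0$ on the sides $\{|p|=b\}$, we find that
\[
z(0,0)\geq\E\Big[z(\sfp_\tau,\st_\tau)\,;\,\max_{r\leq\tau}|\sfp_r|<b\Big]-\eta(\E\tau+\E V).
\]
Conditioning on the path $\st$, the expectation on the right becomes
\[
\E\int_{-b}^b\Gamma_V(0,p)\,z(p,\st_\tau)\,\d p,
\]
where $\Gamma$ is the Dirichlet heat kernel of $(-b,b)$.
By Lemma~\ref{lem: moments} and Chebyshev's inequality, $c\leq V\leq C$ with probability at least $1/2$.
For such $V$, we have $\Gamma_V(0,p)\geq c$ on $[-b/2,b/2]$.
The integral of $z(\cdot,\st_\tau)$ over this interval is at least $1/\Lambda$, by assumption.
Therefore, $z(0,0)\geq c-C\eta$.
\end{proof}

\section{Flat Implies Smooth}
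\label{sec: flat implies smooth}

We now consider a normalized solution whose right-hand side hardly depends on the first variable.
We write $x=(s,t)$.
In this section, constants depend only on $\sigma$ and $C_1$.

\begin{proposition}
\label{prop: flat}
Let $u\in C^1(B_1)$ be a convex function with $u(0)=0=|\nabla u(0)|$ that satisfies \eqref{eqn: normalized}.
Suppose that $\det D^2u=f$ in the Alexandrov sense, where $f$ is continuous and, for some $\epsilon>0$,
\begin{equation}
\label{eqn: flatness}
|f(s,t)-f(0,t)|\leq\epsilon(1+f(0,t)) \text{ in } B_1.
\end{equation}
Then there is a $k\in[0,C]$ such that
\[
\Big|u(s,0)-\frac k2s^2\Big|\leq C\big(|s|^3+\epsilon^{\frac1{10}}\big) \text{ for } |s|<1.
\]
\end{proposition}

\begin{proof}
Since $|u|\leq C$, we may assume that $\epsilon$ and $|s|$ are small.
Set $\phi(t):=f(0,t)$.

\medskip
{\bf Step 1:} We take the partial Legendre transform.

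By \eqref{eqn: normalized}, $\pm u_s(\pm\frac12,0)\geq c$.
So there is a $b\in(0,1/8)$, depending only on $\sigma$ and $C_1$, such that
\[
\pm u_s(\pm\tfrac12,t)>2b \text{ for } |t|\leq2b.
\]
Let $\mathcal R:=(-\frac12,\frac12)\times(-2b,2b)$.
For $|p|,|t|<2b$, there is a unique $s(p,t)\in(-\frac12,\frac12)$ at which $u_s(\cdot,t)=p$.
The function
\[
w(p,t):=\max_{|s|\leq1/2}\big(ps-u(s,t)\big)
\]
is $C^1$, it is convex in $p$, and $w_p=s(p,t)$.
We claim that, for every $\psi\in C_c^\infty((-2b,2b)^2)$,
\begin{equation}
\label{eqn: weak}
\begin{split}
\int w\psi_{pp}\,\d p\,\d t&=\int_{\mathcal R}\psi(u_s,t)\,\d s\,\d t,\\
\int w\psi_{tt}\,\d p\,\d t&=-\int_{\mathcal R}\psi(u_s,t)f\,\d s\,\d t.
\end{split}
\end{equation}
If $u$ is smooth and uniformly convex, this follows from the identities
\[
w_{pp}=\frac1{u_{ss}},\quad w_{tt}=-\frac{\det D^2u}{u_{ss}},\quad \d p\,\d t=u_{ss}\,\d s\,\d t.
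\]
In general, approximate $u$ in $C^1(\overline{\mathcal R})$ by such functions.
Their transforms converge uniformly.
So do the corresponding functions $\psi(u_s,t)$, whose supports stay in a compact subset of $\mathcal R$.
Since their Monge--Amp\`ere measures converge weakly to $f$, \eqref{eqn: weak} passes to the limit.

\medskip
{\bf Step 2:} We mollify in $p$ and apply Proposition~\ref{prop: linear}.

Let $\rho:=\epsilon^{1/5}\leq b/4$, and let $W$ be the convolution of $w$, in the variable $p$, with a standard mollifier $\zeta_\rho$ supported in $(-\rho,\rho)$.
By \eqref{eqn: weak}, in a neighborhood of $Q=[-b,b]^2$,
\[
W_{pp}=\int_{-1/2}^{1/2}\zeta_\rho(p-u_s(s,t))\,\d s
\text{ and }
W_{tt}=-\int_{-1/2}^{1/2}\zeta_\rho(p-u_s(s,t))f(s,t)\,\d s.
\]
In particular, $\partial_p^jW\in C^2(Q)$ for all $j$, and
\[
LW=\int_{-1/2}^{1/2}\zeta_\rho(p-u_s(s,t))\big(\phi(t)-f(s,t)\big)\,\d s.
\]
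So \eqref{eqn: flatness} implies that
\[
|\partial_p^jLW|\leq C\epsilon\rho^{-4}(1+\phi)=C\epsilon^{\frac15}(1+\phi) \text{ for } j\leq3.
\]
Clearly, $|W|+|W_p|\leq C$ and $W_{pp}\geq0$.
By the first inequality in \eqref{eqn: normalized},
\[
W_p(\tfrac b2,t)-W_p(-\tfrac b2,t)\geq s(\tfrac b4,t)-s(-\tfrac b4,t)\geq c.
\]

It remains to check \eqref{eqn: phi}.
Let $I\subset[-b,b]$ be an interval of length $b/4$.
The rectangle $(-\frac12,\frac12)\times I$ contains a disk of radius $b/8$.
By \eqref{eqn: normalized}, its image under $\nabla u$ contains a disk of radius $c$ and is contained in $B_C$.
Hence the integral of $f$ over this rectangle is between $c$ and $C$.
As $\epsilon$ is small, \eqref{eqn: flatness} shows that the same is true of $\int_I\phi$.

Therefore, Proposition~\ref{prop: linear} applies, and
\[
m:=W_{pp}(0,0)\in[c,C] \text{ and } |W_{ppp}(p,0)|\leq C \text{ for } |p|\leq\frac b4.
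\]

\medskip
{\bf Step 3:} We return to $u$.

Note that $|W-w|\leq\rho$ and $w(p,0)\geq0=w(0,0)$.
So, by Taylor's theorem,
\[
\Big|w(p,0)-W_p(0,0)p-\frac m2p^2\Big|\leq C(|p|^3+\rho) \text{ for } |p|\leq\frac b4.
\]
Taking $p=\pm\sqrt\rho$ and using $w(p,0)\geq0$, we see that $|W_p(0,0)|\leq C\sqrt\rho$.
Thus,
\begin{equation}
\label{eqn: w expansion}
\Big|w(p,0)-\frac m2p^2\Big|\leq C_2(|p|^3+\sqrt\rho) \text{ for } |p|\leq\frac b4,
\end{equation}
where $C_2$ depends only on $\sigma$ and $C_1$.
Now $u(s,0)\geq ps-w(p,0)$, and the choice $p=s/m$ gives
\[
u(s,0)\geq\frac{s^2}{2m}-C(|s|^3+\sqrt\rho).
\]
For the opposite inequality, let $p=u_s(s,0)$.
Since $|p|\leq C_1|s|^\sigma$ and $|s|$ is small, we have $|p|\leq b/4$ and $C_2|p|\leq m/4$.
By \eqref{eqn: w expansion},
\[
u(s,0)=ps-w(p,0)\leq ps-\frac m2p^2+C_2|p|^3+C_2\sqrt\rho.
\]
If $|p|\leq4|s|/m$, the right-hand side is at most $s^2/(2m)+C(|s|^3+\sqrt\rho)$.
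Otherwise, it is at most $ps-mp^2/4+C_2\sqrt\rho\leq C_2\sqrt\rho$.
The proposition follows with $k=1/m$, because $\sqrt\rho=\epsilon^{1/10}$.
\end{proof}

\section{Proofs of Theorems~\ref{thm: OT} and \ref{thm: MA}}
\label{sec: proofs}

\subsection{The Monge--Amp\`ere Equation}

\begin{proof}[Proof of Theorem~\ref{thm: MA}]
Let $\sigma$ be as in Lemma~\ref{lem: caff}, and fix open convex sets $U\Subset U'\Subset\Omega$.
Since $u$ is $C^1$ and strictly convex, there is an $h_0>0$ such that $S_{h_0}(x_0)\subset U'$ for all $x_0\in U$.
In this proof, constants depend on $C_0$, $\theta$, $U$, $U'$, and $h_0$, on the Lipschitz constants of $u$ and $G$ in $U'$, and on the norms of $a$ and $1/a$ in $C^\theta(U')$.
Applying the second inequality in \eqref{eqn: normalized} to $S_{h_0}(x_0)$, we find that
\begin{equation}
\label{eqn: diameter}
\diam S_h(x_0)\leq Ch^\sigma \text{ for all } x_0\in U \text{ and } h\leq h_0.
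\end{equation}

Fix $x_0\in U$ and a unit vector $\e$, and let
\[
\psi(s):=u(x_0+s\e)-u(x_0)-s\nabla u(x_0)\cdot\e.
\]
For $0<\xi\leq\xi_0$, with $\xi_0$ a small constant, define
\[
h:=\max\{\psi(\xi),\psi(-\xi)\},\quad \lambda=\lambda(\xi):=\frac h{\xi^2},\quad d:=\diam S_h(x_0).
\]
Then $0<h\leq C\xi\leq h_0$, and $d\leq C\xi^\sigma$ by \eqref{eqn: diameter}.

\medskip
{\bf Step 1:} We normalize $S_h(x_0)$ and measure the flatness of the right-hand side.

Let $A$ and $\tilde u$ be given by Lemma~\ref{lem: caff}.
After composing $A$ with a rotation, we may assume that $A\e_1=\xi'\e$, for some $\xi'>0$.
One of the points $x_0\pm\xi\e$ lies on $\partial S_h(x_0)$.
So $2\leq\xi/\xi'\leq C_1$.
Also, $|A|\leq d$, and hence
\[
|\det A|\leq\xi d.
\]
The function $\tilde u$ solves $\det D^2\tilde u=\tilde f:=\tilde a\tilde G^2$, where
\[
\tilde a(x):=\frac{a(x_0+Ax)}{a(x_0)} \text{ and } \tilde G(x):=\frac{\sqrt{a(x_0)}\,|\det A|}{h}\,G(x_0+Ax).
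\]
In $B_1$, we have $c\leq\tilde a\leq C$ and
\[
|\tilde a-1|\leq Cd^\theta \text{ and } |\partial_1\tilde G|\leq C\,\frac{\xi d}{h}\,\xi=C\,\frac d\lambda.
\]
Set
\[
\epsilon:=d^\theta+\frac d\lambda.
\]
If $\epsilon\leq1$, then
\[
|\tilde G(s,t)^2-\tilde G(0,t)^2|\leq C\epsilon\big(2|\tilde G(0,t)|+C\epsilon\big)\leq C\epsilon\big(1+\tilde G(0,t)^2\big).
\]
So $\tilde f$ satisfies \eqref{eqn: flatness} with $C\epsilon$ in place of $\epsilon$.
By Proposition~\ref{prop: flat} and scaling, there is a $k\in[0,C\lambda]$ such that
\begin{equation}
\label{eqn: one scale}
\Big|\psi(s)-\frac k2s^2\Big|\leq Ch\bigg(\frac{|s|^3}{\xi^3}+\epsilon^{\frac1{10}}\bigg) \text{ for } |s|\leq c\xi.
\end{equation}
If $\epsilon>1$, then \eqref{eqn: one scale} holds with $k=0$, since $0\leq\psi\leq h$ on $[-\xi,\xi]$.

\medskip
{\bf Step 2:} We remove the dependence on $\lambda$.

Let $\kappa:=\sigma\theta/30$.
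Since $h=\lambda\xi^2$,
\[
h\epsilon^{\frac1{10}}\leq\xi^2\big(\lambda d^{\frac\theta{10}}+\lambda^{\frac9{10}}d^{\frac1{10}}\big)\leq C(1+\lambda)\xi^{2+3\kappa}.
\]
Set $r:=\xi^{1+\kappa}$, which is less than $c\xi$ if $\xi_0$ is small.
Then \eqref{eqn: one scale} becomes
\begin{equation}
\label{eqn: two scales}
\Big|\psi(s)-\frac k2s^2\Big|\leq C(1+\lambda(\xi))\,\xi^\kappa r^2 \text{ for } |s|\leq r.
\end{equation}
Taking $s=\pm r$ and recalling that $k\leq C\lambda(\xi)$, we obtain
\[
1+\lambda(\xi^{1+\kappa})\leq C(1+\lambda(\xi)) \text{ for all } \xi\leq\xi_0.
\]
On $[\xi_0^{1+\kappa},\xi_0]$, we have $\lambda\leq C$.
Any smaller $\xi$ is reached from this interval in at most $C\log|\log\xi|$ steps.
Therefore,
\[
\lambda(\xi)\leq C|\log\xi|^C.
\]

We insert this bound in \eqref{eqn: two scales} and let $\delta:=\kappa/2$, which is less than $\kappa/(1+\kappa)$.
It follows that, for every $r\leq c$, there is a $k$ such that
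\[
\Big|\psi(s)-\frac k2s^2\Big|\leq Cr^{2+\delta} \text{ for } |s|\leq r.
\]
The constants do not depend on $x_0\in U$ or on $\e$.
Since third differences annihilate quadratic polynomials, Lemma~\ref{lem: differences} applies, and $u\in C^{2+\delta}_{\rm loc}(U)$.
\end{proof}

\subsection{Optimal Transport}

\begin{proof}[Proof of Theorem~\ref{thm: OT}]
By Lemma~\ref{lem: JS} and invariance of domain, $T=\nabla u$ is a homeomorphism from $X$ to $Y$.
In particular, $u$ is strictly convex in $X$.
Since $\int_Ef=\int_{T(E)}g$ for every Borel set $E\subset X$, $u$ is an Alexandrov solution of
\[
\det D^2u=af \text{ with } a:=\frac1{g\circ T}.
\]
The function $a$ is positive and continuous.
So each point of $X$ is the center of a disk in which $Mu$ is doubling, with twice the constant of $f$.
By Lemma~\ref{lem: caff}, $T$ is locally $C^\sigma$, and hence $a$ is locally $C^{\sigma\theta}$.
Now apply Theorem~\ref{thm: MA} in each such disk, with $G=\sqrt f$.
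\end{proof}

\subsection{Examples}
\label{sec: examples}

Here we justify Remark~\ref{rmk: sharp}.
Our first family of examples is in the spirit of \cite{W}.
For an integer $m\geq3$ and $q>1/2$, let
\[
u:=P^q \text{ with } P:=x_1^2+x_2^{2m}.
\]
This function is $C^1$ and strictly convex, and
\[
f:=\det D^2u=4m(2m-1)q^2\,x_2^{2m-2}P^{2q-2}\bigg(1+(q-1)\frac{2x_1^2+\frac{2m}{2m-1}x_2^{2m}}{P}\bigg).
\]
The last factor lies between two positive constants.
Recall that, for a polynomial $R$ of degree $N$ and a bounded convex set $S$ (\cite{BG}),
\[
|\{x\in S:|R(x)|\leq t\sup\nolimits_S|R|\}|\leq Ct^{\frac1N}|S|.
\]
If $2q-2>-1/(2m)$, this shows that $\int_Sf$ is comparable to
\[
|S|\,\big(\sup\nolimits_Sx_2^{2m-2}\big)\big(\sup\nolimits_SP\big)^{2q-2},
\]
and that each supremum is comparable to the one over $\frac12S$.
So $f$ is doubling.

Moreover, $\sqrt f$ is locally Lipschitz away from the origin.
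Under the scaling $(x_1,x_2)\mapsto(tx_1,t^{1/m}x_2)$, it is homogeneous of degree $2q-1-1/m$.
If $q=1+\frac1{2m}$, then $\sqrt f$ is Lipschitz near the origin, while $u(x_1,0)=|x_1|^{2+1/m}$.
Thus, no single $\delta$ works for all doubling constants.
If $q=1-\frac1{8m}$, then $\sqrt f\in C^{1-\frac5{4m}}$ near the origin, while $u\notin C^{1,1}$.

Finally, let $\varphi_\pm$ be positive solutions, near $0$, of $\varphi\varphi''-2(\varphi')^2=1/2$ with $\varphi_+(0)\neq\varphi_-(0)$.
The function equal to $x_2^2\varphi_\pm(x_1)$ in $\{\pm x_2\geq0\}$ is convex and $C^{1,1}$, and solves $\det D^2u=x_2^2$.
It is not $C^2$.

\section{Proofs of Theorem~\ref{thm: weyl} and Corollary~\ref{cor: minkowski}}
\label{sec: geometry}

\subsection{The Weyl Problem}

If $\g$ is analytic, then so is $K(\exp_p\zeta)$, as a function of $p$ and of the coordinates of $\zeta$ in a local analytic orthonormal frame.
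By Lemma~\ref{lem: analytic} and compactness, $K\circ\exp_p$ is then doubling near the origin, uniformly in $p$.
So it is enough to prove the second statement of Theorem~\ref{thm: weyl}.
In this section, constants depend on $\g$.

We start from the theorem of Guan--Li and Hong--Zuily (\cite{GL,HZ}), in the form in which it is proved.
There are metrics $\g_j$ of positive curvature, converging to $\g$ in $C^2$, and isometric embeddings $\X_j$ of $(\Sph^2,\g_j)$ as convex surfaces, with uniformly bounded $C^2$ norms.
These converge in $C^1$ to a $C^{1,1}$ isometric embedding $\X$ of $(\Sph^2,\g)$ onto the boundary of a convex body.
Let $N$ be its inner unit normal.

Near any of its points, the surface is the graph of a convex function $u\in C^{1,1}(B_\rho)$ with $|\nabla u|\leq1$.
The map $\Phi(x):=\X^{-1}(x,u(x))$ is a $C^1$ diffeomorphism onto its image.
Passing to the limit in the Gauss equation for $\X_j$, we see that
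\begin{equation}
\label{eqn: gauss}
\det D^2u=(1+|\nabla u|^2)^2K\circ\Phi
\end{equation}
in the Alexandrov sense.
Since $\Phi$ is not analytic, we cannot apply Lemma~\ref{lem: analytic} to $K\circ\Phi$.
Instead, we show that graph coordinates and normal coordinates almost agree on every section.

\begin{lemma}
\label{lem: coordinates}
For all $p\in\Sph^2$ and all $\zeta\in T_p\Sph^2$ with $|\zeta|\leq c$,
\[
|\X(\exp_p\zeta)-\X(p)-\d\X_p\zeta|\leq2N(p)\cdot\big(\X(\exp_p\zeta)-\X(p)\big).
\]
\end{lemma}

\begin{proof}
It suffices to prove this for $\X_j$ and $\g_j$, as both sides converge.
Let $\gamma(s):=\X_j(\exp_ps\zeta)$, and let $n(s)$ be the inner normal at $\gamma(s)$.
Since $\gamma$ is a geodesic of a convex surface, $\gamma''=|\gamma''|n$.
The second fundamental forms are uniformly bounded, so $n(s)\cdot n(0)\geq1/2$ on $[0,1]$ if $|\zeta|\leq c$.
Hence, by Taylor's formula and because $n(0)\cdot\gamma'(0)=0$,
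\[
\begin{split}
|\gamma(1)-\gamma(0)-\gamma'(0)|&\leq\int_0^1(1-s)|\gamma''|\,\d s\\
&\leq2\int_0^1(1-s)\gamma''\cdot n(0)\,\d s=2n(0)\cdot(\gamma(1)-\gamma(0)).\qedhere
\end{split}
\]
\end{proof}

\begin{lemma}
\label{lem: weyl doubling}
If $\rho$ is small, then $Mu$ is doubling on sections in $B_\rho$.
\end{lemma}

\begin{proof}
Every nonempty set $S=\{u<\ell\}\Subset B_\rho$ is of the form $S_h(x_0)$.
Let $p:=\Phi(x_0)$, and let $\pi$ be the projection to the horizontal plane.
Define
\[
\iota(\zeta):=x_0+\pi\,\d\X_p\zeta,\quad \Psi:=\iota\circ\exp_p^{-1}\circ\,\Phi,\quad k:=K\circ\exp_p\circ\,\iota^{-1}.
\]
The map $\iota$ is an affine isomorphism with bounded distortion.
So $k$ is doubling in a disk of fixed radius about $x_0$.
Also, $\Psi$ is a diffeomorphism from $B_\rho$ onto its image, with Jacobian between $c$ and $C$.
By \eqref{eqn: gauss},
\begin{equation}
\label{eqn: comparable}
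c\int_{\Psi(E)}k\leq Mu(E)\leq C\int_{\Psi(E)}k \text{ for all Borel } E\subset B_\rho.
\end{equation}
The points of the graph over $S$ are within distance $h$ of the tangent plane at $\X(p)$.
So Lemma~\ref{lem: coordinates} implies that
\begin{equation}
\label{eqn: close}
|\Psi(x)-x|\leq2h \text{ in } S.
\end{equation}

On the other hand, $S$ contains a disk of radius $c\sqrt h$, because $u\in C^{1,1}$.
In particular, $\sqrt h\leq C\rho$.
By convexity, $S$ also contains a disk of radius $c\sqrt h$ about its center of mass $z$.
Thus, if $\rho$ is small, $\overline B_{2h}(z)\subset\frac14S$.
Together with \eqref{eqn: close}, this yields
\[
\Psi(S)\subset2S \text{ and } \tfrac14S\subset\Psi(\tfrac12S).
\]
(For the second inclusion, let $y\in\frac14S$.
Then $\overline B_{2h}(y)\subset\frac12S$, and $x\mapsto y+x-\Psi(x)$ maps this disk to itself.
At a fixed point, $\Psi(x)=y$.)
By \eqref{eqn: comparable} and the doubling property of $k$,
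\[
Mu(S)\leq C\int_{2S}k\leq C\int_{\frac14S}k\leq CMu(\tfrac12S).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: weyl}]
First, the surface is strictly convex.
Otherwise, some supporting plane meets it in a compact convex set with more than one point.
This set has an extreme point, and in graph coordinates about that point, Lemmas~\ref{lem: weyl doubling} and \ref{lem: caff}(i) give a contradiction.

Next, $\sqrt K$ is Lipschitz, since $K$ is nonnegative and $C^2$.
So Theorem~\ref{thm: MA} applies to \eqref{eqn: gauss}, with
\[
a=(1+|\nabla u|^2)^2 \text{ and } G=\sqrt K\circ\Phi,
\]
and $u\in C^{2+\delta}_{\rm loc}(B_\rho)$.
As $N$ is a smooth function of $\nabla u(\pi\X)$ and $\X\in C^{1,1}$, it follows that $N\in C^{1+\delta}$.
Finally, in local coordinates on $\Sph^2$, the Gauss formula
\[
\partial_{ij}\X=\Gamma_{ij}^k\partial_k\X-(\partial_iN\cdot\partial_j\X)N
\]
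holds almost everywhere, and its right-hand side is $C^\delta$.
Covering the surface with finitely many graphs, we conclude that $\X\in C^{2+\delta}(\Sph^2)$.
\end{proof}

\subsection{The Minkowski Problem}

\begin{proof}[Proof of Corollary~\ref{cor: minkowski}]
Let $H$ be the support function, extended to $\R^3$ by homogeneity, and let $F$ be the density of the surface area measure.
In any orthonormal coordinates, $u(x):=H(x,-1)$ is an Alexandrov solution of
\[
\det D^2u=(1+|x|^2)^{-2}F\bigg(\frac{(x,-1)}{\sqrt{1+|x|^2}}\bigg) \text{ in } \R^2.
\]
The right-hand side is nonnegative, analytic, and not identically zero.
By Lemma~\ref{lem: analytic}, it is doubling near every point, and its square root is locally Lipschitz.

Suppose that $u$ agrees with a supporting affine function at more than one point.
By Lemma~\ref{lem: caff}(i), the contact set has no extreme points, so it contains a line.
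Then $\partial u(\R^2)$ is contained in a line, and $Mu=0$, which is false.
Hence $u$ is strictly convex.
Theorem~\ref{thm: MA} and the compactness of $\Sph^2$ complete the proof.
\end{proof}

\end{document}
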